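\documentclass[11pt]{amsart}
\usepackage[margin=1.05in]{geometry}
\usepackage{amssymb,mathtools,esint}
\usepackage[colorlinks=true,linkcolor=blue,citecolor=blue]{hyperref}

\newtheorem{proposition}{Proposition}[section]
\newtheorem{theorem}[proposition]{Theorem}
\newtheorem{lemma}[proposition]{Lemma}
\numberwithin{equation}{section}

\newcommand{\R}{\mathbb{R}}
\newcommand{\Z}{\mathbb{Z}}
\newcommand{\N}{\mathbb{N}}
\newcommand{\T}{\mathbb{T}}
\newcommand{\E}{\mathbb{E}}
\renewcommand{\P}{\mathbb{P}}
\newcommand{\F}{\mathcal{F}}
\newcommand{\A}{\mathcal{A}}
\newcommand{\B}{\mathcal{B}}
\newcommand{\HH}{\mathcal{H}}
\newcommand{\EE}{\mathcal{E}}
\newcommand{\X}{\mathcal{X}}
\renewcommand{\O}{\mathcal{O}}
\renewcommand{\a}{\mathbf{a}}
\newcommand{\q}{\mathbf{q}}
\newcommand{\g}{\mathbf{g}}
\newcommand{\ahom}{\overline{\mathbf{a}}}
\newcommand{\shom}{\overline{\mathbf{s}}}
\newcommand{\lhom}{\overline{\lambda}}
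\newcommand{\Shom}{\overline{S}}
\newcommand{\uhom}{\overline{u}}
\newcommand{\uL}{\underline{L}}
\newcommand{\tr}{\mathsf{t}}
\newcommand{\ep}{\varepsilon}
\newcommand{\la}{\langle}
\newcommand{\ra}{\rangle}

\begin{document}

\title[Parabolic homogenization in high contrast]{Optimal stochastic homogenization of parabolic equations in high contrast}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
We determine the length scale at which linear parabolic equations with random, time-dependent coefficients homogenize, as a function of the ellipticity ratio~$\Theta$. We assume stationarity and a finite range of dependence in time, but no mixing in space. The root mean square homogenization error for the Cauchy problem is then at most~$C\ep\sqrt\Theta$, with an absolute constant~$C$, and both exponents are optimal. The fundamental solution homogenizes at the optimal rate beyond the length~$\sqrt{\Theta\log\Theta}$, which is also sharp. We deduce homogenization of Cauchy-Dirichlet problems and a Lipschitz estimate above a random scale bounded by a fixed power of~$\Theta$. The best previous bound on this scale was $\exp(C\log^2\Theta)$.
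\end{abstract}

\keywords{stochastic homogenization, parabolic equation, high contrast}
\maketitle
\setcounter{tocdepth}{1}
\tableofcontents

\section{Introduction}

\subsection{Motivation and informal summary of results}
This paper concerns the equation
\begin{equation}\label{e.pde}
\partial_t u-\nabla\cdot\left(\a(t,x)\nabla u\right)=0,
\end{equation}
where $\a$ is a stationary random field of matrices, not necessarily symmetric, with ellipticity ratio~$\Theta$. On large scales, its solutions are close to those of an equation
\begin{equation}\label{e.hom}
\partial_t\uhom-\nabla\cdot\left(\ahom\nabla\uhom\right)=0
\end{equation}
with a constant matrix~$\ahom$. We ask how large the scale must be in terms of~$\Theta$, and how fast the error decays beyond it. An example is a passive scalar with molecular diffusivity $\kappa\ll1$ in an unsteady incompressible flow with bounded stream matrix, for which $\Theta\sim\kappa^{-2}$.

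Armstrong, Bordas and Mourrat~\cite{ABM} developed a quantitative theory for~\eqref{e.pde} under a finite range of dependence in space and time. They obtained a large-scale regularity theory and an error of order $\ep^\beta$, where $\ep$ is the ratio of the microscopic to the macroscopic length and $\beta>0$ is small and depends on~$\Theta$. They presented this as a first step towards optimal estimates like those of the elliptic theory~\cite{AKM,GO}. Under a space-time spectral gap inequality, Geng and Xu~\cite{GX} have since constructed stationary correctors and proved whole-space error estimates of order~$\ep$, with a logarithmic loss if $d=2$. See~\cite{PWX} for related expansions of the fundamental solution. These estimates are for fixed~$\Theta$.

The dependence on $\Theta$ is a separate problem. For elliptic equations, Armstrong and Kuusi~\cite{AK} bounded the homogenization length by $\exp(C\log^2\Theta)$ and conjectured a bound by a power of~$\Theta$. This was recently proved by Armstrong, Kuusi and Loher~\cite{AKL}, with a power depending on the dimension. For~\eqref{e.pde}, Lau~\cite{Lau} proved the bound $\exp(C\log^2\Theta)$ and stated the power law as an open problem (see the discussion after Corollary~1.2 there).

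We solve this problem and find the exact power for the Cauchy problem. If $u^\ep$ solves~\eqref{e.pde} in~$\R^d$ with coefficients $\a(t/\ep^2,x/\ep)$ and initial condition~$f$, then
\begin{equation}\label{e.informal}
\sup_{t\ge0}\,\E\left[\|u^\ep(t)-\uhom(t)\|_{L^2(\R^d)}^2\right]^{1/2}\le C\ep\sqrt\Theta\,\|\nabla f\|_{L^2(\R^d)}.
\end{equation}
The constant is absolute, and neither the power of $\ep$ nor that of $\Theta$ can be improved. The coefficients need only decorrelate in time. Their correlations in space are arbitrary.

The proof of~\eqref{e.informal} uses no renormalization. We reveal the coefficients one unit of time after another. During each step, the solution changes by the divergence of a vector field which is controlled by the energy dissipated in that step. The \emph{averaged} response to such a change is square integrable in time, by stationarity and the energy estimate for the adjoint equation. The variance of the solution, integrated over all times, is therefore at most $C\Theta$ times the total dissipation. All of our upper bounds come from this inequality.

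Several ingredients have precedents. Martingale decompositions in time are standard for random walks in space-time environments~\cite{RS}, and temporal decorrelation has long been used for passive tracers~\cite{KP}. Using stationarity to transpose an energy estimate is in the spirit of~\cite{DD,CGO}. Our decomposition into plane waves is the Floquet-Bloch method, see~\cite{BS} and, for random parabolic equations,~\cite{CF}. We also use the oscillating test functions of Murat and Tartar~\cite{MT}. Section~\ref{s.CDP} follows the subadditive approach to stochastic integrability of~\cite{AS,ABM}.

\subsection{Assumptions}
Let $d\ge1$ and $\Theta\ge2$. We denote by $\Omega$ the set of measurable maps $\a:\R\times\R^d\to\R^{d\times d}$ whose values satisfy
\begin{equation}\label{e.ell}
\forall\xi\in\R^d,\qquad \xi\cdot\a\xi\ge\Theta^{-1}|\xi|^2\quad\text{and}\quad \xi\cdot\a\xi\ge|\a\xi|^2.
\end{equation}
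The second condition says that $\xi\cdot\a^{-1}\xi\ge|\xi|^2$. Thus~\eqref{e.ell} is stable under transposition, and it implies $|\a|\le1$. For a Borel set $V\subseteq\R^{1+d}$, let $\F_V$ be generated by the integrals $\int_V\a\varphi$ with $\varphi\in C_c^\infty(\R^{1+d})$. Put $\F_t^-:=\F_{(-\infty,t)\times\R^d}$ and $\F_t^+:=\F_{(t,\infty)\times\R^d}$. We fix a probability measure $\P$ on~$(\Omega,\F_{\R^{1+d}})$ with two properties:
\begin{enumerate}
\item[(P1)] $\P$ is invariant under the translations $T_{(k,z)}\a:=\a(\cdot+k,\cdot+z)$, for $(k,z)\in\Z\times\Z^d$.
\item[(P2)] $\F_0^-$ and $\F_1^+$ are independent.
\end{enumerate}
The stronger hypothesis of~\cite{ABM} is used only to improve one tail estimate:
\begin{enumerate}
\item[(P3)] $\F_V$ and $\F_W$ are independent whenever $\operatorname{dist}(V,W)\ge1$.
\end{enumerate}
Each assumption is inherited by the \emph{reflected field} $\a^\tr(-t,x)$, which governs the adjoint equation.

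Our normalization is a choice of units. Suppose that $\xi\cdot\a\xi\ge\max\{\lambda|\xi|^2,\Lambda^{-1}|\a\xi|^2\}$, that the law is $\tau\Z\times\ell\Z^d$-stationary, and that the range of dependence in time is~$\tau$. Replace $\tau$ or $\ell$ by an integer multiple so that $\Lambda\tau\le\ell^2\le4\Lambda\tau$, and take these as units. We obtain~\eqref{e.ell} with $\Theta=4\Lambda/\lambda$. In terms of the original parameters, the unit of length is comparable to $(\ell^2+\Lambda\tau)^{1/2}$.

\subsection{Notation}
We write $\|\cdot\|$ and $(\cdot,\cdot)$ for the norm and scalar product of complex $L^2(\R^d)$, and $\hat f$ for the unitary Fourier transform. Set $\T:=[-\pi,\pi]^d$. Let $\B$ be the space of $f\in L^2(\R^d)$ with $\hat f$ supported in~$\T$, and let $\Pi$ be the orthogonal projection onto~$\B$. Note that $\|f-\Pi f\|\le\|\nabla f\|$.

The solution operator of~\eqref{e.pde} from time $s$ to time $t$ is denoted by $S(t,s)$. It is an $\F_{(s,t)\times\R^d}$-measurable contraction of $L^2(\R^d)$. The semigroup of~\eqref{e.hom} is~$\Shom(t)$. The kernels of $S(t,0)$ and $\Shom(t)$ are $P(t,x,y)$ and $\overline P(t,x-y)$. The matrix $\ahom$ is given by the usual formula~\eqref{e.ahom}. Its symmetric part is~$\shom$, and $\lhom\in[\Theta^{-1},1]$ is the least eigenvalue of~$\shom$. The adapted balls and cylinders are
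\[
\widetilde B_r:=\shom^{1/2}B_r\quad\text{and}\quad W_r:=(-r^2,0)\times\widetilde B_r.
\]

For a cylinder $V=I\times U$, the space $H^1_{\rm par}(V)$ consists of the $u\in L^2(I;H^1(U))$ with $\partial_tu\in L^2(I;H^{-1}(U))$. Those vanishing on the lateral boundary and at the initial time form $H^1_{{\rm par},\sqcup}(V)$, and those solving~\eqref{e.pde} form~$\A(V)$. We set $(u)_V:=\fint_Vu$ and $\|u\|_{\uL^2(V)}^2:=\fint_V|u|^2$.

We abbreviate $\E_k:=\E[\,\cdot\,|\F_k^-]$. For $X\ge0$, the notation $X\le\O_s(A)$ means that $\E[\exp((X/A)^s)]\le2$. The constants $C,c>0$ are absolute in Sections~\ref{s.fluc} and~\ref{s.cauchy}. Afterwards they may depend on~$d$. They never depend on $\Theta$ or~$\P$.

\subsection{Statement of the main results}
We assume (P1) and (P2) throughout.

\begin{theorem}[The Cauchy problem]\label{t.cauchy}
There is an absolute constant $C$ such that, for every $f\in L^2(\R^d)$ and $t>0$, the solutions $u(t):=S(t,0)f$ and $\uhom(t):=\Shom(t)f$ satisfy
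\begin{equation}\label{e.main}
\E\left[\|u(t)-\uhom(t)\|^2\right]\le C\Theta\min\left\{\|\nabla f\|^2,\ \frac{\|f\|^2}{\lhom t}\right\}.
\end{equation}
Moreover,
\begin{equation}\label{e.mainfluc}
\left\|u-\E[u]\right\|_{L^2((0,\infty)\times\R^d)}\le\O_1\big(C\sqrt\Theta\,\|f\|\big).
\end{equation}
\end{theorem}

The first bound in~\eqref{e.main} rescales to~\eqref{e.informal}. The second says that any given initial condition has homogenized once the diffusive length $(\lhom t)^{1/2}$ is a large multiple of~$\sqrt\Theta$. In the course of the proof we construct stationary correctors in every dimension, with $L^2$ norm at most $C\sqrt\Theta$ (Proposition~\ref{p.mean}).

At the price of a logarithm in the threshold, all initial conditions can be treated at once.

\begin{theorem}[The fundamental solution]\label{t.kernel}
There exists $C(d)<\infty$ such that, whenever $\lhom t\ge C\Theta\log\Theta$,
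\begin{equation}\label{e.kernel}
\int_{[0,1]^d}\E\left[\|P(t,\cdot,y)-\overline P(t,\cdot-y)\|^2\right]dy\le\frac{C\Theta}{\lhom t}\,\|\overline P(t,\cdot)\|^2
\end{equation}
and
\begin{equation}\label{e.uniform}
\E\bigg[\sup_{\|f\|\le1}\|S(t,0)f-\Shom(t)f\|_{L^2(\widetilde B_{\sqrt t})}^2\bigg]\le\frac{C\Theta}{\lhom t}.
\end{equation}
\end{theorem}

We show in Appendix~\ref{s.opt} that, for $d\ge2$, the factor $\Theta$ in~\eqref{e.main} and the threshold $\Theta\log\Theta$ for~\eqref{e.kernel} are optimal, even under~(P3). The last theorem bounds the random homogenization scale, in the sense considered in~\cite{ABM,Lau}.

\begin{theorem}[The Cauchy-Dirichlet problem and regularity]\label{t.scale}
Let $s:=2$, or $s:=d+2$ if {\rm(P3)} holds. There exist $C(d)<\infty$ and a random variable
\[
\X\le\O_s\left(C\Theta^{32}\right)
\]
with the following properties.
\begin{enumerate}
\item[(i)] Let $r\ge\X$ and let $V=I\times U\subseteq(-r^2,0)\times B_r$ be an open cylinder with $U$ convex. For every $u\in\A(V)$, the solution $\uhom\in u+H^1_{{\rm par},\sqcup}(V)$ of~\eqref{e.hom} satisfies
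\[
\frac1r\|u-\uhom\|_{L^2(V)}\le\Big(\frac\X r\Big)^{1/20}\|\nabla u\|_{L^2(V)}.
\]
\item[(ii)] For every $\X\le r\le R$ and $u\in\A(W_R)$,
\[
\frac1r\|u-(u)_{W_r}\|_{\uL^2(W_r)}\le\frac CR\|u-(u)_{W_R}\|_{\uL^2(W_R)}.
\]
\end{enumerate}
\end{theorem}

The value $s=d+2$ is the endpoint of the range $s<d+2$ obtained in~\cite{ABM}. The exponents $32$ and $1/20$ are independent of the dimension, but we do not claim that they are sharp. Our results do not contain the elliptic theorem of~\cite{AKL}, since a nontrivial static random field violates~(P2). We also do not treat the degenerate coefficients and weaker temporal mixing conditions allowed in~\cite{Lau}.

\subsection{Outline of the paper}
Section~\ref{s.fluc} contains the variance estimate described above. In Section~\ref{s.cauchy} we apply it to plane waves, construct the correctors and prove Theorem~\ref{t.cauchy}. Theorems~\ref{t.kernel} and~\ref{t.scale} are proved in Sections~\ref{s.kernel} and~\ref{s.CDP}. The examples are in Appendix~\ref{s.opt}.

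\section{Fluctuations of solutions}\label{s.fluc}

\subsection{Energy estimates}
Let $u(t)=S(t,0)f$. For $k\in\N=\{0,1,\dots\}$, define
\[
D_k:=\operatorname{Re}\int_k^{k+1}(\a\nabla u,\nabla u)\,dt\quad\text{and}\quad\tilde u_k:=\int_k^{k+1}u(t)\,dt.
\]
The energy identity and~\eqref{e.ell} give, for every $\a\in\Omega$,
\begin{equation}\label{e.energy}
\sum_{k\ge0}D_k\le\frac12\|f\|^2,\qquad\int_k^{k+1}\|\a\nabla u\|^2\le D_k,\qquad\|\nabla\tilde u_k\|^2\le\int_k^{k+1}\|\nabla u\|^2\le\Theta D_k.
\end{equation}
A solution which dissipates little cannot move much. The square root in the first estimate below is needed for the sharp result.

\begin{lemma}\label{l.move}
For every $t\in[k,k+1]$,
\[
\|u(t)-\tilde u_k\|^2\le3\sqrt\Theta\,D_k\quad\text{and}\quad\|u(t)-\Pi u(k+1)\|^2\le C\Theta D_k.
\]
\end{lemma}

\begin{proof}
Let $w:=u-\tilde u_k$, with all time integrals taken over $[k,k+1]$. We have $\int\|\nabla w\|^2\le\int\|\nabla u\|^2\le\Theta D_k$. By the equation,
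\[
\int\|w\|^2=\iint(u(t)-u(t'),w(t))\,dt'\,dt\le\int\|\a\nabla u\|\int\|\nabla w\|\le\sqrt\Theta\,D_k.
\]
Since $\partial_t\|w\|^2=-2\operatorname{Re}(\a\nabla u,\nabla w)$, the oscillation of $\|w\|^2$ is at most $2\sqrt\Theta D_k$. This proves the first estimate. The second follows from the first and $\|\tilde u_k-\Pi\tilde u_k\|^2\le\Theta D_k$.
\end{proof}

\subsection{The averaged response}
For $z\in\Z^d$ and a function $F$ on $\Omega\times\R^d$, set
\[
(\tau_zF)(\a,x):=F(T_{(0,z)}\a,x-z).
\]
By (P1), $\tau_z$ is unitary on $L^2(\Omega\times\R^d)$. It acts on deterministic functions by translation, and it commutes with $\nabla$, $S(t,s)$ and $S(t,s)^*$.

\begin{lemma}\label{l.transpose}
Let $Y_n:\B\to L^2(\Omega\times\R^d;\mathbb C^j)$, $n\in\N$, be linear operators commuting with every~$\tau_z$. Suppose that $\sum_n\E[\|Y_nh\|^2]\le M\|h\|^2$ for every $h\in\B$. Then, for every finite sequence $(h_n)$ in~$\B$,
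\[
\E\bigg[\Big\|\sum_nY_nh_n\Big\|^2\bigg]\le M\sum_n\|h_n\|^2.
\]
\end{lemma}

\begin{proof}
The operator $Y_n^*Y_{n'}$ on $\B$ commutes with integer translations. It is therefore a Fourier multiplier, with a symbol $c_{nn'}\in L^\infty(\T)$. For each $N$ and almost every~$\xi$, the matrix $(c_{nn'}(\xi))_{n,n'\le N}$ is Hermitian and nonnegative. By hypothesis its trace is at most~$M$, and hence so is its norm. The claim follows from Plancherel's theorem.
\end{proof}

\begin{lemma}\label{l.response}
Suppose that $w=\nabla\cdot\g$, where $w$ and $\g$ belong to $L^2(\Omega\times\R^d)$. For every $k\in\Z$, almost surely,
\[
\sum_{N\ge k+1}\left\|\Pi\,\E_k[S(N,k+1)w]\right\|^2\le C\,\E_k\left[\sqrt\Theta\,\|w\|^2+\Theta\|\g\|^2\right].
\]
\end{lemma}

\begin{proof}
By (P1), we may assume that $k=-1$. For $h\in\B$ and $n\ge1$, set
\[
A_nh:=\int_0^1S(n,t)^*h\,dt\quad\text{and}\quad B_nh:=S(n,0)^*h-A_nh,
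\]
and let $A_0h:=0$ and $B_0h:=h$. The function $v(t):=S(0,-t)^*h$ solves~\eqref{e.pde} for the reflected field, with $v(0)=h$. By (P1), the pair $(A_nh,B_nh)$ has the same law as $(\tilde v_{n-1},v(n)-\tilde v_{n-1})$ for $n\ge1$. Hence~\eqref{e.energy} and Lemma~\ref{l.move} give
\begin{equation}\label{e.AB}
\sum_n\E\left[\|\nabla A_nh\|^2\right]\le\Theta\|h\|^2\quad\text{and}\quad\sum_n\E\left[\|B_nh\|^2\right]\le3\sqrt\Theta\,\|h\|^2.
\end{equation}
Let $(h_n)$ be a deterministic finite sequence in $\B$ with $\sum\|h_n\|^2\le1$. Then
\[
\sum_n\big(\E_{-1}[S(n,0)w],h_n\big)=\E_{-1}\Big[\Big(w,\sum_nB_nh_n\Big)-\Big(\g,\sum_n\nabla A_nh_n\Big)\Big].
\]
The two sums on the right are $\F_0^+$-measurable, and thus independent of~$\F_{-1}^-$. By the conditional Cauchy-Schwarz inequality,~\eqref{e.AB} and Lemma~\ref{l.transpose}, the right side has modulus at most
\[
\big(3\sqrt\Theta\,\E_{-1}[\|w\|^2]\big)^{1/2}+\big(\Theta\,\E_{-1}[\|\g\|^2]\big)^{1/2}.
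\]
We conclude by taking the supremum over a countable dense set of such sequences.
\end{proof}

\subsection{The variance estimate}
Let $G_n:=\E[S(n,0)]$ be the averaged solution operator. If $g$ is $\F_k^-$-measurable and $N\ge k+1$, then (P1) and (P2) imply that
\begin{equation}\label{e.freeze}
\E_k[S(N,k+1)g]=G_{N-k-1}g.
\end{equation}

\begin{proposition}\label{p.variance}
Let $f\in L^2(\Omega\times\R^d)$ be $\F_0^-$-measurable, let $u(t)=S(t,0)f$, and set
\[
Z^2:=\sum_{n\ge0}\ \sup_{t\in[n,n+1]}\|u(t)-\Pi G_nf\|^2.
\]
Then $\E[Z^2]\le C\Theta\,\E[\|f\|^2]$. If $f$ is deterministic, then $Z\le\O_1(C\sqrt\Theta\,\|f\|)$.
\end{proposition}

\begin{proof}
\emph{Step 1.} We decompose the solution into martingale differences. For $N\ge1$ and $k\ge1$, set
\[
\Delta_0(N):=\Pi\big(\E_0[u(N)]-G_{N-1}f\big)\quad\text{and}\quad\Delta_k(N):=\Pi\,(\E_k-\E_{k-1})[u(N)].
\]
Since $u(N)$ is $\F_N^-$-measurable, $\Delta_k(N)=0$ for $k>N$ and
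\begin{equation}\label{e.telescope}
\Pi\big(u(N)-G_{N-1}f\big)=\sum_{k\ge0}\Delta_k(N).
\end{equation}
By~\eqref{e.freeze}, $\Delta_0(N)=\Pi\,\E_0[S(N,1)(u(1)-u(0))]$. For $k\ge1$, formula~\eqref{e.freeze} shows that $\E_k[S(N,k+1)u(k-1)]$ is $\F_{k-1}^-$-measurable. It follows that $\Delta_k=X_k-\E_{k-1}[X_k]$, where
\[
X_k(N):=\begin{cases}\Pi\,\E_k\big[S(N,k+1)(u(k+1)-u(k-1))\big]&\text{if }N>k,\\ \Pi\,(u(k)-u(k-1))&\text{if }N=k,\\0&\text{if }N<k.\end{cases}
\]

\emph{Step 2.} We estimate the differences in the Hilbert norm $\|X\|_*^2:=\sum_{N\ge1}\|X(N)\|^2$. We have $u(k+1)-u(k-1)=\nabla\cdot\g$ with $\g:=\int_{k-1}^{k+1}\a\nabla u\,dt$. By~\eqref{e.energy} and Lemma~\ref{l.move},
\[
\|\g\|^2\le2(D_{k-1}+D_k)\quad\text{and}\quad\|u(k+1)-u(k-1)\|^2\le C\sqrt\Theta\,(D_{k-1}+D_k).
\]
Similar bounds hold for the increment over a single step. Lemma~\ref{l.response} therefore yields
\[
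\|X_k\|_*^2\le C\Theta\,\E_k[D_{k-1}+D_k]\quad\text{and}\quad\|\Delta_0\|_*^2\le C\Theta\,\E_0[D_0].
\]
Recall that $\sum D_k\le\frac12\|f\|^2$. With $L:=C\sqrt\Theta\,\|f\|$, we obtain, for every $j\ge0$,
\begin{equation}\label{e.BMO}
\|\Delta_j\|_*\le L\quad\text{and}\quad\sum_{k>j}\E_j\left[\|\Delta_k\|_*^2\right]\le\sum_{k>j}\E_j\left[\|X_k\|_*^2\right]\le L^2.
\end{equation}
Thus the martingale $M_j:=\sum_{k\le j}\Delta_k$ converges, and $\E[\|M_\infty\|_*^2]\le2\E[L^2]$. By~\eqref{e.telescope} and the second estimate of Lemma~\ref{l.move}, we have $Z\le\|M_\infty\|_*+CL$. This proves the first claim.

\emph{Step 3.} For deterministic $f$, we use the John-Nirenberg argument. Let $j_0:=0$, and let $j_{i+1}$ be the first $j>j_i$ with $\|M_j-M_{j_i}\|_*\ge2L$. By~\eqref{e.BMO} and Doob's inequality, $\P[j_{i+1}<\infty]\le\frac14\P[j_i<\infty]$. Since the increments are bounded by~$L$, it follows that $\P[\|M_\infty\|_*>3iL]\le4^{-i}$ for every $i\ge1$.
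\end{proof}

\section{Correctors and homogenization of the Cauchy problem}\label{s.cauchy}

\subsection{Plane waves}
Let $\HH$ be the space of $F:\Omega\times\R^d\to\mathbb C$ such that $\tau_zF=F$ for every $z\in\Z^d$ and
\[
\|F\|_\HH^2:=\la|F|^2\ra<\infty,\qquad\text{where}\quad\la F\ra:=\E\bigg[\int_{[0,1]^d}F\bigg].
\]
The translations in $x$ alone form a unitary group on $\HH$ generated by~$\nabla$, so we may integrate by parts inside~$\la\cdot\ra$. The time shift $(\sigma F)(\a,x):=F(T_{(1,0)}\a,x)$ is also unitary.

For $\xi\in\T$, put $\nabla_\xi:=\nabla+i\xi$ and let $w_\xi$ solve
\begin{equation}\label{e.wave}
\partial_tw_\xi=\nabla_\xi\cdot(\a\nabla_\xi w_\xi),\qquad w_\xi(0)=1.
\end{equation}
By the standard variational theory, this equation is well posed in~$\HH$, its solution operator is a contraction, and $w_\xi(t)$ is continuous in~$\xi$. Equations in $\HH$ hold almost surely in the sense of distributions, so $e^{i\xi\cdot x}w_\xi$ solves~\eqref{e.pde}. We define
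\[
m_\xi(t):=\la w_\xi(t)\ra\quad\text{and}\quad\nu_\xi(t):=\|w_\xi(t)-m_\xi(t)\|_\HH,
\]
both of modulus at most one. Since $m_\xi'=i\xi\cdot\la\a\nabla_\xi w_\xi\ra$ and $i\xi m_\xi=\la\nabla_\xi w_\xi\ra$, the energy identity gives
\begin{equation}\label{e.waveenergy}
\int_0^\infty\|\a\nabla_\xi w_\xi\|_\HH^2\le\frac12,\qquad\int_0^\infty|m_\xi'|^2\le\frac{|\xi|^2}2,\qquad\int_0^\infty|m_\xi|^2\le\frac\Theta{2|\xi|^2}.
\end{equation}

The map $F\mapsto(2\pi)^{-d/2}\int_\T e^{i\xi\cdot x}F(\xi)\,d\xi$ is an isometry from $L^2(\T;\HH)$ into $L^2(\Omega\times\R^d)$. To see this, split $\R^d$ into the cubes $z+[0,1]^d$, move each to the origin using (P1), and sum over $z$ by Parseval's identity. The map turns $\nabla_\xi$ into $\nabla$ and commutes with multiplication by~$\a$. By uniqueness, it sends $\hat f(\xi)w_\xi(t)$ to $S(t,0)f$ when $f\in\B$. Thus, for every $f,g\in\B$,
\begin{equation}\label{e.fiber}
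\E\left[\|S(t,0)f-g\|^2\right]=\int_\T\|\hat f(\xi)w_\xi(t)-\hat g(\xi)\|_\HH^2\,d\xi.
\end{equation}

\begin{lemma}\label{l.nu}
For every $\xi\in\T$ and $t\ge0$,
\begin{equation}\label{e.nu}
\sum_{n\ge0}\nu_\xi(t+n)^2\le C\Theta\quad\text{and}\quad\nu_\xi(t)^2\le\frac{C\Theta}{\sum_{n\ge0}|m_\xi(n)|^2}\le C\Theta|\xi|^2.
\end{equation}
\end{lemma}

\begin{proof}
The right side of~\eqref{e.fiber} is at least $\int_\T|\hat f(\xi)|^2\nu_\xi(t)^2\,d\xi$. Since $f\in\B$ is arbitrary, Proposition~\ref{p.variance} gives the first estimate for almost every~$\xi$. Continuity and Fatou's lemma extend it to every~$\xi$.

The solution of the equation in~\eqref{e.wave} which equals $m_\xi(n)$ at time $n$ equals $m_\xi(n)\sigma^nw_\xi(t)$ at time $t+n$. By contraction, it lies within distance $\nu_\xi(n)$ of $w_\xi(t+n)$. Comparing the distances of these two functions to the constants, we get
\[
|m_\xi(n)|\,\nu_\xi(t)\le\nu_\xi(t+n)+\nu_\xi(n).
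\]
Squaring and summing over $n$ gives the second estimate. The last one holds because, by~\eqref{e.waveenergy}, $|m_\xi(n)-1|\le\frac12$ for $n\le\frac12|\xi|^{-2}$.
\end{proof}

\subsection{Construction of stationary correctors}

\begin{lemma}\label{l.corrector}
For every $e\in\R^d$, there is a unique real solution $\phi_e:\R\to\HH$ of
\begin{equation}\label{e.corrector}
\partial_t\phi_e=\nabla\cdot\big(\a(e+\nabla\phi_e)\big)
\end{equation}
such that $\phi_e(t+1)=\sigma\phi_e(t)$ and $\la\phi_e(t)\ra=0$. It satisfies
\begin{equation}\label{e.corrcrude}
\sup_t\|\phi_e(t)\|_\HH^2\le\liminf_{\delta\to0}\frac{C\Theta}{\delta^2\sum_n|m_{\delta e}(n)|^2}\le C\Theta|e|^2.
\end{equation}
\end{lemma}

\begin{proof}
Let $\psi$ solve~\eqref{e.corrector} with $\psi(0)=0$, so that $\la\psi(t)\ra=0$. For $\xi=\delta e$, the function $1+i\delta\psi$ solves~\eqref{e.wave} up to the error
\[
\delta^2\big(e\cdot\a(e+\nabla\psi)+\nabla_\xi\cdot(\psi\,\a e)\big).
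\]
By the energy estimate, $w_{\delta e}(t)=1+i\delta\psi(t)+O(\delta^2)$ for each fixed~$t$. Hence $\|\psi(t)\|_\HH=\lim_{\delta\downarrow0}\nu_{\delta e}(t)/\delta$, and Lemma~\ref{l.nu} shows that $\psi$ satisfies~\eqref{e.corrcrude}.

Consider the continuous affine map of $\HH$ which solves~\eqref{e.corrector} from time $0$ to time $1$ and then applies~$\sigma^{-1}$. The orbit of zero is the bounded sequence $\sigma^{-n}\psi(n)$. Any weak limit point of its Ces\`aro means is a fixed point, and this gives~$\phi_e$. For $t\in[0,1]$, $\phi_e(t)$ is a weak limit of averages of $\sigma^{-n}\psi(n+t)$, so~\eqref{e.corrcrude} holds.

The difference of two such solutions has the same norm at all integer times. By the energy identity it is constant in $x$, and hence in~$t$. It is thus a $\sigma$-invariant random variable with mean zero. It vanishes because (P2) makes the time shift ergodic.
\end{proof}

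We define the homogenized matrix by
\begin{equation}\label{e.ahom}
\ahom e:=\int_0^1\la\q_e\ra\,dt,\qquad\q_e:=\a(e+\nabla\phi_e).
\end{equation}
Testing~\eqref{e.corrector} with $\phi_e$ gives
\begin{equation}\label{e.ahomenergy}
e\cdot\ahom e=\int_0^1\la(e+\nabla\phi_e)\cdot\a(e+\nabla\phi_e)\ra\,dt\ge\int_0^1\|\q_e\|_\HH^2\,dt.
\end{equation}
By Jensen's inequality, $\ahom$ satisfies~\eqref{e.ell}. Applying Lemma~\ref{l.corrector} to the reflected field gives adjoint correctors~$\phi_e^*$, which solve
\[
-\partial_t\phi_e^*=\nabla\cdot\q_e^*,\qquad\q_e^*:=\a^\tr(e+\nabla\phi_e^*).
\]
The derivative of the $1$-periodic function $\la\phi_e\phi_{e'}^*\ra$ is $e'\cdot\la\q_e\ra-e\cdot\la\q_{e'}^*\ra$. The homogenized matrix of the reflected field is therefore~$\ahom^\tr$.

\subsection{Control of the mean of a plane wave}

\begin{proposition}\label{p.mean}
For every $e\in\R^d$ and $t\in\R$,
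\begin{equation}\label{e.corrsharp}
\|\phi_e(t)\|_\HH^2+\|\phi_e^*(t)\|_\HH^2\le C\Theta\,e\cdot\ahom e.
\end{equation}
Moreover, for every $\xi\in\T\setminus\{0\}$, with $\mu:=\xi\cdot\ahom\xi$,
\begin{equation}\label{e.mean}
\sup_{t\ge0}|m_\xi(t)-e^{-\mu t}|^2\le C\Theta|\xi|^2\quad\text{and}\quad\int_0^\infty|m_\xi(t)-e^{-\mu t}|^2\,dt\le\frac{C\Theta}{\lhom}.
\end{equation}
\end{proposition}

\begin{proof}
Note that $\lhom|\xi|^2\le\mu\le|\xi|^2$. If $|\xi|>1$, then~\eqref{e.mean} follows from $|m_\xi|\le1$ and~\eqref{e.waveenergy}. We assume $|\xi|\le1$ and drop the subscript~$\xi$ from $w,m,\nu,\phi^*$ and~$\q^*$. We write $\|\cdot\|_2$ for the norm of $L^2(0,\infty)$. Let $K\ge\Theta$ be any constant such that $\|\phi_e^*(t)\|_\HH^2\le K\,e\cdot\ahom e$ for all $e$ and~$t$. By~\eqref{e.corrcrude}, we may start with $K=C\Theta^2$.

\emph{Step 1.} We derive an approximate differential equation for~$m$. The equations for $w$ and $\phi^*$ give
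\begin{align*}
\partial_t\la w(1-i\phi^*)\ra&=i\la\q^*\cdot\nabla_\xi w\ra+\la\phi^*\,\xi\cdot\a\nabla_\xi w\ra-i\la\q^*\cdot\nabla w\ra\\
&=-\la w\,\xi\cdot\q^*\ra+\la\phi^*\,\xi\cdot\a\nabla_\xi w\ra.
\end{align*}
The function $\theta(t):=\int_0^t(\la\xi\cdot\q^*\ra-\mu)$ is $1$-periodic. By~\eqref{e.ahomenergy} we have $\int_0^1\|\q^*\|_\HH^2\le\mu$, and so $|\theta|\le|\xi|\sqrt\mu$. Define
\[
b:=\theta m-i\la(w-m)\phi^*\ra,\qquad R:=\theta m'-\la(w-m)\,\xi\cdot\q^*\ra+\la\phi^*\,\xi\cdot\a\nabla_\xi w\ra.
\]
Since $\la\phi^*\ra=0$, the identity above becomes
\begin{equation}\label{e.ode}
(m+b)'+\mu m=R,\qquad m(0)=1,\quad b(0)=0.
\end{equation}
By the periodicity of $\|\q^*\|_\HH$ and~\eqref{e.nu},
\[
\int_0^\infty\nu^2\,\|\q^*\|_\HH^2=\int_0^1\|\q^*(t)\|_\HH^2\sum_n\nu(t+n)^2\,dt\le C\Theta\mu,
\]
and likewise $\|\nu\|_2^2\le C\Theta$. Combining these bounds with~\eqref{e.waveenergy}, we obtain
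\begin{equation}\label{e.Rb}
\|R\|_2\le C\sqrt{K\mu}\,|\xi|,\qquad\sup|b|\le C\sqrt{K\mu},\qquad\|b\|_2\le C\sqrt{K\Theta\mu}.
\end{equation}

\emph{Step 2.} We prove~\eqref{e.corrsharp} and the first part of~\eqref{e.mean}. Solving~\eqref{e.ode} gives
\begin{equation}\label{e.duhamel}
m(t)-e^{-\mu t}=-b(t)+\int_0^te^{-\mu(t-t')}(R+\mu b)(t')\,dt'.
\end{equation}
Hence
\begin{equation}\label{e.supK}
|m(t)-e^{-\mu t}|\le2\sup|b|+\mu^{-1/2}\|R\|_2\le C\sqrt K\,|\xi|.
\end{equation}
Take $\xi=\delta e$ with $e\ne0$ and $\delta$ small. Then~\eqref{e.supK} implies that $|m(n)|\ge\frac13$ for $n\le1/\mu$, so that $\delta^2\sum_n|m(n)|^2\ge(9\,e\cdot\ahom e)^{-1}$. Inserting this into~\eqref{e.corrcrude} gives~\eqref{e.corrsharp} for~$\phi_e$, with a constant independent of~$K$. The same argument for the reflected field gives it for~$\phi_e^*$. We may therefore take $K=C\Theta$ from now on, and~\eqref{e.supK} is the desired bound.

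\emph{Step 3.} We show that $\|m-e^{-\mu t}\|_2\le C|\xi|\sqrt{\Theta/\mu}$, which implies the second part of~\eqref{e.mean}. If $\Theta|\xi|^2\le1$, then $\|b\|_2\le C\sqrt\Theta$. The claim follows from~\eqref{e.duhamel}, whose right side has norm at most $2\|b\|_2+\mu^{-1}\|R\|_2$.

If $\Theta|\xi|^2>1$, we first average in time. Set $T:=\sqrt\Theta/|\xi|$ and $g_T(t):=\fint_t^{t+T}g$. By~\eqref{e.waveenergy}, $\|m-m_T\|_2\le T\|m'\|_2\le\sqrt\Theta$. By~\eqref{e.ode},
\[
m_T'+\mu m_T=R_T-T^{-1}\big(b(\cdot+T)-b\big),\qquad|m_T(0)|\le1.
\]
Using~\eqref{e.Rb}, we deduce that
\[
\|m_T\|_2+\|e^{-\mu t}\|_2\le2\mu^{-1/2}+\mu^{-1}\big(\|R\|_2+2T^{-1}\|b\|_2\big)\le C|\xi|\sqrt{\Theta/\mu}.\qedhere
\]
\end{proof}

\subsection{The proof of Theorem~\ref{t.cauchy}}
For use in the next section, we also show that, for every $\F_0^-$-measurable $f\in L^2(\Omega\times\R^d)$ and $t>0$,
\begin{equation}\label{e.adapted}
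\E\left[\|S(t,0)f-\Shom(t)f\|^2\right]\le\frac{C\Theta}{\lhom t}\,\E\left[\|f\|^2\right].
\end{equation}

\begin{proof}[Proof of Theorem~\ref{t.cauchy} and of~\eqref{e.adapted}]
The left side of~\eqref{e.mainfluc} is at most $Z+\E[Z]$, so this estimate follows from Proposition~\ref{p.variance}.

\emph{Step 1.} We prove the first bound in~\eqref{e.main}. By Lemma~\ref{l.nu} and Proposition~\ref{p.mean},
\begin{equation}\label{e.waveerror}
\sup_t\|w_\xi(t)-e^{-t\xi\cdot\ahom\xi}\|_\HH^2\le C\Theta|\xi|^2\quad\text{and}\quad\int_0^\infty\|w_\xi(t)-e^{-t\xi\cdot\ahom\xi}\|_\HH^2\,dt\le\frac{C\Theta}\lhom.
\end{equation}
The first of these and~\eqref{e.fiber} handle the initial condition~$\Pi f$. The remainder $f^\perp:=f-\Pi f$ contributes an error of norm at most $2\|f^\perp\|\le2\|\nabla f\|$.

\emph{Step 2.} We show that, for $\F_0^-$-measurable~$f$,
\begin{equation}\label{e.integrated}
\E\bigg[\int_0^\infty\|u(t)-\uhom(t)\|^2\,dt\bigg]\le\frac{C\Theta}\lhom\,\E\left[\|f\|^2\right].
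\end{equation}
By Proposition~\ref{p.variance}, it suffices to prove the deterministic inequality
\[
\int_0^\infty\|\Pi G_{\lfloor t\rfloor}f-\Shom(t)f\|^2\,dt\le\frac{C\Theta}\lhom\|f\|^2,\qquad f\in L^2(\R^d).
\]
For $\Pi f$, this follows from~\eqref{e.fiber},~\eqref{e.waveerror} and Proposition~\ref{p.variance}. The remainder has the form $f^\perp=\nabla\cdot\g$ with $\|\g\|\le\|f\|$. Lemma~\ref{l.response} and~\eqref{e.freeze} thus give $\sum_n\|\Pi G_nf^\perp\|^2\le C\Theta\|f\|^2$. Finally, $\int_0^\infty\|\Shom(t)f^\perp\|^2\,dt\le\Theta\|f\|^2$ by Plancherel's theorem.

\emph{Step 3.} We prove~\eqref{e.adapted}, which contains the second bound in~\eqref{e.main}. We may assume that $t\ge2$. By Lemma~\ref{l.move}, applied to both $u$ and~$\uhom$, the integral in~\eqref{e.integrated} can be replaced by a sum over integer times. Hence there is a deterministic integer $n\in[t/2,t]$ such that
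\[
\E\left[\|u(n)-\uhom(n)\|^2\right]\le\frac{C\Theta}{\lhom t}\,\E\left[\|f\|^2\right].
\]
Since $S(t,n)$ is a contraction,
\[
\|u(t)-\uhom(t)\|\le\|u(n)-\uhom(n)\|+\|(S(t,n)-\Shom(t-n))\uhom(n)\|.
\]
The function $\uhom(n)$ is $\F_0^-$-measurable and $n\ge1$, so it is independent of $S(t,n)$. It satisfies $\|\nabla\uhom(n)\|^2\le(\lhom n)^{-1}\|f\|^2$. Step~1 therefore bounds the last term as required.
\end{proof}

\section{Homogenization of the fundamental solution}\label{s.kernel}

Since~\eqref{e.adapted} allows the initial condition to depend on the past, it can be iterated.

\begin{proof}[Proof of Theorem~\ref{t.kernel}]
For a random integral operator $\Gamma$ commuting with the~$\tau_z$, we set
\[
[\Gamma]^2:=\int_{[0,1]^d}\E\left[\|\Gamma(\cdot,y)\|^2\right]dy=\int_{[0,1]^d}\E\left[\|\Gamma(x,\cdot)\|^2\right]dx.
\]
The two expressions agree, as one sees by splitting $\R^d$ into unit cubes and using~(P1). Put
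\[
H(k):=[S(k,0)]\quad\text{and}\quad\gamma(t):=[\Shom(t)]=\|\overline P(t,\cdot)\|=(8\pi t)^{-d/4}(\det\shom)^{-1/4}.
\]
The sequence $H$ is nonincreasing. Nash's bound $\|P(t,\cdot,y)\|\le C(\Theta/t)^{d/4}$, see~\cite{Nash}, gives $H(1)\le C\Theta^{d/4}$. This bound uses only the energy identity and the $L^1$ contraction, and does not require symmetry.

\emph{Step 1.} Write $\epsilon(t)^2$ for the factor $C\Theta/(\lhom t)$ in~\eqref{e.adapted}. We claim that, for $t>0$ and integers $k,n\ge1$,
\begin{align}
H(k+n)&\le\epsilon(n)H(k)+\gamma(n),\label{e.rec1}\\
[S(k+t,0)-\Shom(k+t)]&\le\epsilon(t)H(k)+\epsilon(k)\gamma(t).\label{e.rec2}
\end{align}
Applying~\eqref{e.adapted} from time $k$ to the initial conditions $P(k,\cdot,y)$ gives
\[
[(S(k+t,k)-\Shom(t))S(k,0)]\le\epsilon(t)H(k).
\]
Next, the kernel of $\Shom(t)\Gamma$, as a function of its second variable, is $\Gamma^*$ applied to the deterministic function $\overline P(t,x-\cdot)$. By contraction, and by~\eqref{e.main} for the reflected field, we get
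\[
[\Shom(t)S(k,0)]\le\gamma(t)\quad\text{and}\quad[\Shom(t)(S(k,0)-\Shom(k))]\le\epsilon(k)\gamma(t).
\]
Both claims follow from the triangle inequality.

\emph{Step 2.} We bound $H$. Let $n_0$ be the least positive integer with $\epsilon(n_0)\le2^{-1-d/4}$. Then $n_0\le C\Theta/\lhom\le C\Theta^2$, and so $H(1)\le C\Theta^{d}\gamma(n_0)$. Iterating~\eqref{e.rec1} with $n=n_0$, we find an integer $k_0\le Cn_0\log\Theta$ with $H(k_0)\le3\gamma(n_0)$. Set $k_j:=k_{j-1}+2^jn_0$. By~\eqref{e.rec1} and induction, $H(k_j)\le3\gamma(2^jn_0)$. If $k\ge2k_0$ and $k_j\le k<k_{j+1}$, then $2^jn_0\ge k/8$. Hence $H(k)\le C\gamma(k)$ for every $k\ge2k_0$.

\emph{Step 3.} For $t\ge4k_0$, we use~\eqref{e.rec2} with $k=\lceil t/2\rceil$ and with $t-k$ in place of~$t$. This gives~\eqref{e.kernel}. The ellipsoid $\widetilde B_{\sqrt t}$ has all semi-axes larger than one, so it meets at most $C\gamma(t)^{-2}$ unit lattice cubes. We obtain~\eqref{e.uniform} by bounding the operator norm by the Hilbert-Schmidt norm.
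\end{proof}

\section{The Cauchy-Dirichlet problem and regularity theory}\label{s.CDP}

\subsection{A subadditive quantity}
We call $r$ dyadic if $r\in\{1,2,4,\dots\}$. We then set $Q_r:=(0,r^2)\times(0,r)^d$, and call its translates by $r^2\Z\times r\Z^d$ the \emph{$r$-cubes}. The parabolic Poincar\'e inequality \cite[Corollary~3.4]{ABM} states that, if $u\in H^1_{\rm par}(Q)$ and $\partial_tu=\nabla\cdot\g$ in an $r$-cube~$Q$, then
\begin{equation}\label{e.poincare}
\|u-(u)_Q\|_{L^2(Q)}\le Cr\big(\|\nabla u\|_{L^2(Q)}+\|\g\|_{L^2(Q)}\big).
\end{equation}
As in the coarse-graining inequalities of~\cite{AK,Lau}, we compare the mean flux of a solution with its mean gradient. Define
\[
\EE(Q):=\sup\bigg\{\Big|\fint_Q(\a-\ahom)\nabla u\Big|\ :\ u\in\A(Q),\ \|\nabla u\|_{\uL^2(Q)}\le1\bigg\}\le2.
\]
This is $\F_Q$-measurable, since a countable dense set of boundary data suffices in the supremum. By the Cauchy-Schwarz inequality, $\EE(Q_r)^2$ is at most the average of $\EE(Q)^2$ over the $\rho$-cubes $Q\subseteq Q_r$, for every dyadic $\rho\le r$.

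\begin{lemma}\label{l.EE}
For every dyadic $r$, we have $\E[\EE(Q_r)^2]\le C(\Theta/r)^{1/6}$.
\end{lemma}

\begin{proof}
We may assume $r\ge\Theta$. Set $\delta:=(\Theta/r)^{1/6}$, and let $\rho$ be the least dyadic number with $\rho\ge\sqrt{\Theta r}$. Then $\Theta\le\rho\le r$. Fix a unit vector~$e$ and put $\g:=\q_e^*-\ahom^\tr e$.

\emph{Step 1.} We show that
\begin{equation}\label{e.fluxavg}
\E\left[|(\g)_{Q_\rho}|^2\right]\le C\Theta/\rho.
\end{equation}
Since $(\g)_{Q_\rho}$ has mean zero, it suffices by reflection to bound the variance of $(\q_e)_{Q_\rho}$. Divide $(0,\rho^2)$ into $\rho$ intervals of length~$\rho$. On each interval~$J$, let $\psi$ solve~\eqref{e.corrector} with zero initial condition, and put $\q':=\a(e+\nabla\psi)$. The energy identity for $\phi_e-\psi$ gives
\[
\int_J\|\q_e-\q'\|_\HH^2\le\tfrac12\|\phi_e(0)\|_\HH^2\le C\Theta.
\]
Thus $\E[|(\q_e-\q')_{Q_\rho}|^2]\le C\Theta/\rho$. By~\eqref{e.ahomenergy}, the averages of $\q'$ over the sets $J\times(0,\rho)^d$ have second moments at most~$C$. They are independent for nonadjacent intervals, by~(P2). Hence the variance of $(\q')_{Q_\rho}$ is at most $C/\rho$, and~\eqref{e.fluxavg} follows.

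\emph{Step 2.} Let $u\in\A(Q_r)$ with $(u)_{Q_r}=0$ and $\|\nabla u\|_{\uL^2}\le1$, all norms being taken over~$Q_r$. Choose $\zeta\in C_c^\infty(Q_r;[0,1])$ with $|\{\zeta\ne1\}|\le C\delta|Q_r|$ and $|\nabla^j\partial_t^l\zeta|\le C\delta^{-j-l}r^{-j-2l}$ for $j+l\le2$. Expanding $\int\partial_t(\zeta u\phi_e^*)=0$ by means of the two equations, we find
\begin{equation}\label{e.tartar}
\fint_{Q_r}\zeta\,e\cdot(\a-\ahom)\nabla u=\fint_{Q_r}\phi_e^*\big(\nabla\zeta\cdot\a\nabla u-u\,\partial_t\zeta\big)-\fint_{Q_r}u\,\nabla\zeta\cdot\g.
\end{equation}
Removing $\zeta$ from the left side costs at most~$C\delta^{1/2}$. Let $F_\rho$ denote the function which equals $(F)_Q$ on each $\rho$-cube~$Q$. By~\eqref{e.poincare}, $\|u\|_{\uL^2}\le Cr$ and $\|u-u_\rho\|_{\uL^2}\le C\rho$. For $F:=u\nabla\zeta$, this implies
\[
\|F\|_{\uL^2}\le C\delta^{-1}\quad\text{and}\quad\|F-F_\rho\|_{\uL^2}\le\|F-u_\rho(\nabla\zeta)_\rho\|_{\uL^2}\le C\rho\,\delta^{-2}r^{-1}.
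\]
Writing $\fint F\cdot\g=\fint(F-F_\rho)\cdot\g+\fint F_\rho\cdot\g_\rho$ in~\eqref{e.tartar}, we obtain
\[
\Big|\fint_{Q_r}e\cdot(\a-\ahom)\nabla u\Big|\le C\Big(\delta^{1/2}+\frac{\|\phi_e^*\|_{\uL^2}}{\delta r}+\frac{\rho\,\|\g\|_{\uL^2}}{\delta^2r}+\frac{\|\g_\rho\|_{\uL^2}}\delta\Big).
\]
The right side does not depend on~$u$. We have $\rho/r\le2\delta^3$ and $\Theta/\rho\le\delta^3$. By~\eqref{e.corrsharp},~\eqref{e.ahomenergy} and~\eqref{e.fluxavg}, the second moment of the right side is at most~$C\delta$. Summing over a basis of vectors $e$ completes the proof.
\end{proof}

\begin{lemma}\label{l.tail}
With $s$ as in Theorem~\ref{t.scale}, for every dyadic $r$ and $\eta\in(0,1]$,
\[
\P[\EE(Q_r)>\eta]\le C\exp\left(-c\,(\eta^{14}r/\Theta)^s\right).
\]
\end{lemma}

\begin{proof}
By Lemma~\ref{l.EE}, there is a dyadic $\rho\le C\Theta\eta^{-12}$ with $\E[\EE(Q_\rho)^2]\le\eta^2/2$. We may assume $r\ge2\rho$, as otherwise the bound is trivial. Group the $\rho$-cubes of $Q_r$ into $(r/\rho)^2$ time layers. By (P2), the averages of $\EE^2$ over the even layers are independent, and so are those over the odd layers. Under (P3), we instead split the $(r/\rho)^{d+2}$ cubes by parity into $2^{d+1}$ families of independent cubes. In both cases, subadditivity and Hoeffding's inequality bound the probability by $C\exp(-c\eta^4(r/\rho)^s)$. We conclude since $\eta^4\ge\eta^{2s}$.
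\end{proof}

\subsection{A deterministic error estimate}

\begin{lemma}\label{l.det}
There exists $c_0(d)\in(0,1)$ with the following property. Let $\eta\in(0,1]$, let $\rho\le c_0\eta^3\Theta^{-3}r$ be dyadic, and suppose that $\EE(Q)\le c_0\eta\,\Theta^{-1/2}$ for every $\rho$-cube $Q\subseteq(-r^2,0)\times B_r$. Then, for all $V,u,\uhom$ as in Theorem~\ref{t.scale}{\rm(i)},
\[
\|u-\uhom\|_{L^2(V)}\le\eta r\|\nabla u\|_{L^2(V)}.
\]
\end{lemma}

\begin{proof}
Normalize so that $\|\nabla u\|_{L^2(V)}=1$. The function $w:=u-\uhom\in H^1_{{\rm par},\sqcup}(V)$ solves
\[
\partial_tw-\nabla\cdot(\ahom\nabla w)=\nabla\cdot((\a-\ahom)\nabla u),
\]
so $\|\nabla w\|_{L^2(V)}\le2\Theta$. Let $B_\ell(x_0)$ be a largest ball in~$U$. Hardy's inequality in convex domains~\cite{MMP} states that $\|h/\operatorname{dist}(\cdot,\partial U)\|_{L^2(U)}\le2\|\nabla h\|_{L^2(U)}$ for $h\in H_0^1(U)$. It gives $\|w\|_{L^2(V)}\le4\Theta\ell$. We may therefore assume that $\ell\ge\eta r/(4\Theta)$, and also that $w\ne0$.

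\emph{Step 1.} We argue by duality. Let $v$ solve $-\partial_tv-\nabla\cdot(\shom\nabla v)=w/\|w\|_{L^2(V)}$ in~$V$, with zero lateral and terminal data. Then
\begin{equation}\label{e.dual}
\|w\|_{L^2(V)}=-\int_V\nabla v\cdot(\a-\ahom)\nabla u.
\end{equation}
Squaring the equation for $v$ and integrating shows that $\partial_tv$ and $\nabla\cdot(\shom\nabla v)$ have norm at most one in $L^2(V)$, and that $\int_U\nabla v\cdot\shom\nabla v\le1$ at each time. In a bounded convex domain, every $h\in H_0^1$ with $\Delta h\in L^2$ satisfies $\|\nabla^2h\|_{L^2}\le\|\Delta h\|_{L^2}$, see \cite[Chapter~3]{Gr}. Using this in $\shom^{-1/2}U$, we get
\begin{equation}\label{e.v}
\|\partial_tv\|_{L^2(V)}+\|\nabla^2v\|_{L^2(V)}\le2\Theta,\qquad\sup_t\|\nabla v(t)\|_{L^2(U)}\le\sqrt\Theta,\qquad\|\nabla v\|_{L^2(V)}\le r\sqrt\Theta.
\end{equation}

\emph{Step 2.} Let $V'$ be the union of the $\rho$-cubes contained in~$V$. In each such cube $Q$, we split $\nabla v$ into $(\nabla v)_Q$ and a remainder. We estimate the remainder by~\eqref{e.poincare}, using $\partial_t\partial_jv=\nabla\cdot(e_j\partial_tv)$. By~\eqref{e.v} and the hypothesis on $\EE$, the contribution of $V'$ to~\eqref{e.dual} is at most
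\[
c_0\eta\,\Theta^{-1/2}\|\nabla v\|_{L^2(V)}+C\rho\,\Theta\le Cc_0\eta r.
\]

\emph{Step 3.} We estimate the boundary layer. Put $U_\theta:=x_0+\theta(U-x_0)$. By convexity, $U_\theta+B_{(1-\theta)\ell}\subseteq U$. Take $1-\theta=\sqrt d\,\rho/\ell\le Cc_0\eta^2\Theta^{-2}$, which is at most $\frac12$ if $c_0$ is small. Almost every point of $V\setminus V'$ either lies in $I\times(U\setminus U_\theta)$ or is within time $\rho^2$ of an endpoint of~$I$. For $h\in H^1(U)$,
\[
\int_{U\setminus U_\theta}h^2=\int_\theta^1\frac{d\theta'}{\theta'}\int_{U_{\theta'}}\nabla\cdot\big((x-x_0)h^2\big)\le C(1-\theta)\int_U\big(h^2+r|h||\nabla h|\big).
\]
With $h=\partial_jv$ and~\eqref{e.v}, this yields
\[
\|\nabla v\|_{L^2(V\setminus V')}^2\le C(1-\theta)\Theta^{3/2}r^2+2\rho^2\Theta\le Cc_0\eta^2r^2.
\]
Hence~\eqref{e.dual} is at most $C\sqrt{c_0}\,\eta r$, and we choose $c_0$ accordingly.
\end{proof}

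\subsection{The proof of Theorem~\ref{t.scale}}

\begin{proof}
\emph{Step 1.} We define $\X$ and prove (i). Suppose that $\eta\in(0,1]$ and $Y:=\eta^{18}\Theta^{-12}r\ge1/c_0$. Let $\rho$ be the largest dyadic number allowed in Lemma~\ref{l.det}, and let $\mathcal G(r,\eta)$ be the event that the hypothesis of that lemma holds. By Lemma~\ref{l.tail} and a union bound,
\[
1-\P[\mathcal G(r,\eta)]\le C(\Theta/\eta)^{3(d+2)}\exp\left(-c\,(Y\Theta/\eta)^s\right)\le C\exp(-cY^s).
\]
In the last inequality we used $2(Y\Theta/\eta)^s\ge Y^s+\Theta/\eta$. For $\eta=(R/r)^{1/20}$, we have $Y=(r/R)^{1/10}R\,\Theta^{-12}$. Let $\X_0$ be the least dyadic $R\ge\Theta^{12}/c_0$ such that $\mathcal G(r,(R/r)^{1/20})$ holds for every dyadic $r\ge R$. Summing over $r$ gives
\[
\P[\X_0>R]\le C\exp\left(-c\,(R\,\Theta^{-12})^s\right),
\]
and so $\X_0\le\O_s(C\Theta^{12})$. We set $\X:=(C_1\Theta)^{20}\X_0$, with $C_1(d)\ge1$ chosen below. Given $r\ge\X$, we apply Lemma~\ref{l.det} at the dyadic scale in $[r,2r)$ to get
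\begin{equation}\label{e.CDP}
\frac1r\|u-\uhom\|_{L^2(V)}\le\frac2{C_1\Theta}\Big(\frac\X r\Big)^{1/20}\|\nabla u\|_{L^2(V)}.
\end{equation}

\emph{Step 2.} We prove (ii) by the iteration of~\cite{AL,AS}. Set
\[
A(r):=\frac1r\|u-(u)_{W_r}\|_{\uL^2(W_r)}\quad\text{and}\quad E(r):=\frac1r\inf_{b\in\R,\,p\in\R^d}\|u-b-p\cdot\shom^{-1/2}x\|_{\uL^2(W_r)}.
\]
There is a cutoff function between $W_{r/2}$ and $W_r$ with gradient at most $C\sqrt\Theta/r$. By~\eqref{e.ell}, the Caccioppoli inequality therefore reads $\|\nabla u\|_{\uL^2(W_{r/2})}\le C\Theta A(r)$. For $r\in[\X,R]$, estimate~\eqref{e.CDP} with $V=W_{r/2}$ then provides a solution $\uhom$ of~\eqref{e.hom} with
\[
\frac1r\|u-\uhom\|_{\uL^2(W_{r/2})}\le\frac C{C_1}\Big(\frac\X r\Big)^{1/20}A(r).
\]
In the variables $(t,\shom^{-1/2}x)$, the function $\uhom$ solves the heat equation in a standard cylinder. Interior estimates for its second spatial derivatives and its time derivative give $\theta(d)\in(0,\frac14]$ such that
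\[
E(\theta r)\le\frac12E(r)+\frac C{C_1}\Big(\frac\X r\Big)^{1/20}A(r).
\]
Consider the radii $r_j:=\theta^jR$ which are at least~$\X$, and put $M:=\max_jA(r_j)$. Summing the previous display gives $\sum_jE(r_j)\le2A(R)+CM/C_1$. The optimal slopes $p_j$ satisfy
\[
|p_0|\le CA(R),\qquad|p_{j+1}-p_j|\le CE(r_j),\qquad A(r_j)\le E(r_j)+|p_j|.
\]
Thus $M\le CA(R)+CM/C_1$, and $M\le CA(R)$ if $C_1$ is large. This implies (ii), since $A(r)\le CA(r_j)$ for $r\in[\theta r_j,r_j]$.
\end{proof}

\appendix
\section{Optimality of the estimates}\label{s.opt}

\subsection{The length scales}
We use the classical double porosity geometry. Let $d\ge2$ and $\mathcal I:=(0,\frac12)^d+\Z^d$. Consider any law satisfying (P1) and (P2) under which $\a=\Theta^{-1}\mathrm{Id}$ for $x\in\mathcal I$, while $\xi\cdot\a\xi\ge\frac12|\xi|^2$ elsewhere. This is compatible with~(P3).

\begin{proposition}
For such a law and large $\Theta$, we have $\lhom\ge\frac14$, and there exist $t\ge c\Theta$ and $f\ne0$ such that, almost surely,
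\[
\|u(t)-\uhom(t)\|\ge c\max\big\{\|f\|,\ \sqrt\Theta\,\|\nabla f\|\big\}.
\]
Moreover, at time $t=(32\pi^2)^{-1}\Theta\log\Theta$, the left side of~\eqref{e.kernel} is larger than $\|\overline P(t,\cdot)\|^2$.
\end{proposition}

\begin{proof}
Let $\chi_j$ be the indicator of the union of the lines in direction $e_j$ which miss~$\mathcal I$. Then $\la\chi_j\ra\ge\frac12$ and $\la\chi_j\partial_j\phi_e\ra=0$. By~\eqref{e.ahomenergy},
\[
e\cdot\ahom e\ge\frac12\sum_j\int_0^1\la\chi_j(e\cdot e_j+\partial_j\phi_e)^2\ra\,dt\ge\frac14|e|^2.
\]

Fix a smooth periodic function $\zeta$ with mean one and support in~$\mathcal I$. Let $f$ be real, with $\hat f$ supported in $\{\varrho\le|\xi|\le2\varrho\}$ for some $\varrho\le1$. The Fourier transform of $f^2$ is supported in $\{|\xi|\le4\}$, so $(f,\zeta f)=\|f\|^2$. Both $\|\zeta f\|$ and $\|\Delta(\zeta f)\|$ are at most $K\|f\|$, for some $K(d)\ge1$. Since $\partial_t(u,\zeta f)=\Theta^{-1}(u,\Delta(\zeta f))$, at time $t=\Theta/(2K)$ we have
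\[
\|u(t)\|\ge\frac{\|f\|}{2K},\qquad\text{while}\qquad\|\uhom(t)\|\le\exp\Big(-\frac{\varrho^2\Theta}{8K}\Big)\|f\|.
\]
The choice $\varrho^2=8K\log(4K)/\Theta$ gives the lower bound on the error.

By the maximum principle, $P$ dominates the Dirichlet heat kernel of $\Theta^{-1}\Delta$ in~$(0,\frac12)^d$. In the notation of Section~\ref{s.kernel}, this gives $[S(t,0)]\ge\exp(-4\pi^2dt/\Theta)$. At the stated time, this lower bound equals $\Theta^{-d/8}$, whereas $\gamma(t)\le C\Theta^{-d/4}$.
\end{proof}

\subsection{The fluctuations}
Let $\a(t,x)=\alpha_{\lfloor t\rfloor}\mathrm{Id}$, where the $\alpha_n$ are independent and equal $1$ with probability $\Theta^{-1}$, and $\Theta^{-1}$ otherwise. This law satisfies (P1) and (P2), and
\[
\hat u(t,\xi)=\exp(-|\xi|^2\Sigma_t)\hat f(\xi),\qquad\Sigma_t:=\int_0^t\alpha_{\lfloor t'\rfloor}\,dt'.
\]
Take $\Theta\ge4$ and $\hat f$ supported in $\{1\le|\xi|\le2\}$. For $t\in[\Theta/2,\Theta]$, each of the events $\{\Sigma_t=t/\Theta\}$ and $\{\Sigma_t\ge t/\Theta+\frac12\}$ has probability at least~$c$. Hence $\E[\|u(t)-\E[u(t)]\|^2]\ge c\|f\|^2$ for these times, and the factor $\sqrt\Theta$ in~\eqref{e.mainfluc} is optimal.

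Finally, fix $\Theta$, let $t\to\infty$, and take $\hat f$ supported in $\{1\le t|\xi|^2\le4\}$. By the central limit theorem for~$\Sigma_t$, the fluctuations of $u(t)$ have order $t^{-1/2}\|f\|$, which is comparable to $\|\nabla f\|$. The rates in~\eqref{e.informal} and~\eqref{e.main} therefore cannot be improved.

\end{document}
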